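# Correlation Functions of the Half-Filled Hubbard Chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $U>0$ we calculate all equal-time correlation functions in a translation invariant ground state of the half-filled Hubbard chain. The mean value of an operator on $n$ sites is a finite sum of integrals of multiplicity at most $8n(n+1)$. The integrands are explicit rational matrices paired with the density matrices of the inhomogeneous XXX chain. The proof rests on a total difference identity and on a degree count which shows that the form factor expansion terminates. It follows that all correlation functions are analytic in $U>0$. Their strong coupling series converge for $U>4$, with coefficients polynomial in $\log 2$ and odd zeta values.

## 1. Introduction

The ground state correlation functions of the Heisenberg chain are known completely. They are traces of products of vertex operators, and on $n$ sites they are given by $n$-fold integrals [JM]. In the isotropic case these are the traces of type I intertwining operators of the Yangian double [KLP]. The same integrals follow from the algebraic Bethe ansatz [KMT]. They reduce to polynomials in $\log 2$ and odd zeta values [BK, BJMST].

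The corresponding problem for the Hubbard chain
$$H=-\sum_{x,\sigma}\big(c^\dagger_{x\sigma}c_{x+1,\sigma}+c^\dagger_{x+1,\sigma}c_{x\sigma}\big)+U\sum_x\big(n_{x\uparrow}-\tfrac12\big)\big(n_{x\downarrow}-\tfrac12\big)\tag{1.1}$$
has been open since its solution by Lieb and Wu [LW]; see [EFGKK, KR]. The energy determines the double occupancy and the nearest neighbour hopping. There are also results at $U=\infty$ [OS, IPA], in low orders of $1/U$ [T], and on critical exponents [FK]. Recent work gives the propagator of finitely many electrons [IFS], and factorization identities for operators built from conservation laws of integrable chains [F]. To our knowledge, no exact formula for a general local operator at finite $U$ was known.

The goal of this paper is such a formula at half filling, for all $U>0$ and all operators $O$ on $n$ consecutive sites:
$$\langle O\rangle=\sum_{m=0}^{8n(n+1)}\frac1{m!}\int_{[0,\pi]^m}\frac{d^mk}{\pi^m}\ \operatorname{tr}\Big(D_m(2\cos k_1,\dots,2\cos k_m)\,F^O_m(k)\Big).\tag{1.2}$$
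Here $D_m$ is the XXX density matrix. The entries of $F_m^O$ are rational in $U$ and $\cos k_j$, and are obtained from a two-step recursion.

By a translation invariant ground state we mean a translation invariant state of the infinite chain with the least possible energy per site. We prove that (1.2) defines one. Such a state is expected to be unique. We do not prove uniqueness, nor that the ground states of finite rings converge to it. Two published results are used as input: the properties of $D_m$ listed in Section 2, and the Lieb–Wu value of the energy, quoted in Section 7.

Several tools are borrowed. Bethe vectors are written as matrix products, as in [AL]. Mean values are expanded in diagonal form factors, in the spirit of [K, LM, P]. Solutions of residue equations are compared through their lowest components, as in the classification of local operators [S, N]. The action of $\mathfrak{sl}_2[u]$ in Section 3 is akin to the loop symmetry found in [BZ]. The main new point is that the expansion terminates.

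The paper is organized as follows. Section 2 recalls the XXX density matrices and introduces an exchange algebra. In Section 3 the sum over all configurations of a half chain is evaluated by a total difference identity. Section 4 decomposes the form factors of a local operator into finitely many elementary towers. In Section 5 we show that their diagonal values vanish beyond a fixed order. Formula (1.2) is derived in Section 6, and Section 7 identifies the state as a ground state. The last section treats the dependence on $U$.

## 2. XXX Density Matrices and the Exchange Algebra

Let $V=\mathbb C^2$ with basis labelled by $\uparrow,\downarrow$, let $P$ be the flip of $V\otimes V$, and put
$$\check R(u)=\frac{h+uP}{h+u}.$$
This matrix satisfies the Yang–Baxter equation, $\check R(u)\check R(-u)=1$ and $\check R(0)=1$. The physical value of the parameter is $h=iU$.

Let $D_m(\theta_1,\dots,\theta_m)\in\operatorname{End}V^{\otimes m}$ be the ground state density matrix of $m$ adjacent sites of the infinite XXX antiferromagnet with inhomogeneities $\lambda_j=\pm\theta_j/(iU)$. The common sign is a convention, fixed by (D2). We use the following known facts.

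- **(D1)** $D_0=1$. For real $\theta$ the matrix $D_m$ is real analytic and positive semidefinite.
- **(D2)** With $\check R=\check R_{j,j+1}(\theta_j-\theta_{j+1})$ and $h=iU$, we have $D_m(\dots,\theta_{j+1},\theta_j,\dots)=\check R\,D_m(\dots,\theta_j,\theta_{j+1},\dots)\,\check R^{-1}$.
- **(D3)** $\operatorname{tr}_1D_m=D_{m-1}(\theta_2,\dots,\theta_m)$ and $\operatorname{tr}_mD_m=D_{m-1}(\theta_1,\dots,\theta_{m-1})$.
- **(D4)** With $\theta=\theta_1-\theta_2$,
$$\operatorname{tr}\Big(D_2\,\frac{1-P}2\Big)=(U^2+\theta^2)\,p(\theta),\qquad p(\theta)=\frac1U\int_0^\infty\frac{\cos\theta t}{1+e^{Ut}}\,dt .$$
- **(D5)** $D_m$ is meromorphic in $\lambda$, with poles only where some $\lambda_j-\lambda_l$ is a nonzero integer. It is a polynomial of degree at most $m/2$ in the functions $\sum_{r\ge1}(-1)^{r+1}r/(r^2-(\lambda_j-\lambda_l)^2)$, with coefficients in $\mathbb Q(\lambda_1,\dots,\lambda_m)$.

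Positivity holds because $D_m$ is a thermodynamic limit of reduced density matrices of finite chains [KMT]. For the other properties see [BJMST, Sections 2 and 3]. In the trace representation, (D2) and (D3) are the exchange and inversion relations of the intertwining operators [JM, KLP].

Now let $h$ be a variable. Consider generators $\xi_{j\sigma}$ and $\bar\xi_{l\sigma}$, where $j,l=1,2,\dots$. To $\xi_j$ we attach a variable $u_j$ and a vector $e_j=(e^0_j,e^1_j)$. To $\bar\xi_l$ we attach $v_l$ and $f_l=(f_l^0,f_l^1)$. Coefficients are rational in $h,u,v$ and polynomial in $e,f$. The relations are
$$\xi_l\otimes\xi_j=-\check R(u_j-u_l)\,\xi_j\otimes\xi_l\qquad(j\ne l),\tag{2.1}$$
and the same for $\bar\xi$ with $(u,h)$ replaced by $(v,-h)$. The $\xi$ commute with the $\bar\xi$. A monomial is zero if a label is repeated among its $\xi$'s or among its $\bar\xi$'s. By the Yang–Baxter equation and unitarity, the monomials with increasing labels form a basis.

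The *component* $X_{I,I'}$ of an element $X$ is its part with $\xi$-labels $I$ and $\bar\xi$-labels $I'$. We allow infinitely many components. An element is *balanced* if only $|I|=|I'|$ occurs. This number is called the *order*, and $X_m$ denotes the part of order $m$. A dot denotes summation over spin, and $t_{jl}=\xi_j\cdot\bar\xi_l$.

For a function $\psi(u,e)$, polynomial in $u$ and linear in $e$, set
$$a_\sigma(\psi)=\sum_j\psi(u_j,e_j)\,\xi_{j\sigma},\qquad \bar a_\sigma(\psi)=\sum_l\psi(v_l,f_l)\,\bar\xi_{l\sigma}.$$
Separating the triplet and singlet parts of (2.1) gives
$$\{\xi_{j\sigma},\xi_{l\sigma'}\}=h\,\varepsilon_{\sigma\sigma'}\zeta_{jl},\qquad \zeta_{jl}=\frac{\xi_{j\uparrow}\xi_{l\downarrow}-\xi_{j\downarrow}\xi_{l\uparrow}}{h+u_j-u_l}=-\zeta_{lj},$$
where $\varepsilon$ is antisymmetric and $\varepsilon_{\uparrow\downarrow}=1$. Put $\eta(\psi,\chi)=\sum_{j\ne l}\psi(u_j,e_j)\chi(u_l,e_l)\zeta_{jl}$. This expression is antisymmetric in $\psi,\chi$, and
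$$\{a_\sigma(\psi),a_{\sigma'}(\chi)\}=h\,\varepsilon_{\sigma\sigma'}\,\eta(\psi,\chi),\qquad \eta(u\psi,\psi)=a_\uparrow(\psi)a_\downarrow(\psi).\tag{2.2}$$
Indeed, both sides of the second identity equal $\sum_{j<l}\psi(u_j,e_j)\psi(u_l,e_l)(u_j-u_l)\zeta_{jl}$.

The square of a generic linear combination of the four elements $a_\sigma(\psi),a_\sigma(\chi)$ is a nonzero multiple of $\eta(\psi,\chi)$. Hence $\eta(\psi,\chi)$ commutes with all four. The barred versions of these statements hold with $-h$ in place of $h$.

## 3. A Total Difference Identity

Let $W(e,f)=e^1f^0-e^0f^1$. Write $a^0=a(e^0)$ and $a^1=a(e^1)$, and define
$$b=a^1_\uparrow a^1_\downarrow,\qquad \eta=\eta(e^1,e^0)=\sum_{j<l}W(e_j,e_l)\zeta_{jl},$$
together with their barred versions. Put
$$\tau=a^1\cdot\bar a^1,\qquad K=a^1\cdot\bar a^0-a^0\cdot\bar a^1=\sum_{j,l}W(e_j,f_l)\,t_{jl},\qquad \kappa=K+2h\,\eta\bar\eta .$$
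We have $e^{\tau}=1+\tau+b\bar b$. In Section 6 this will be the sum over the four states of one site.

Let $\delta$ be the derivation which multiplies $X_{I,I'}$ by $\sum_Iu_j-\sum_{I'}v_l$. It is invertible in positive orders. Define a balanced element $Z$ by
$$\delta Z=Z\kappa,\quad Z_0=1,\qquad\text{that is,}\qquad Z_m=\delta^{-1}\big(Z_{m-1}K+2h\,Z_{m-2}\,\eta\bar\eta\big).\tag{3.1}$$

For a polynomial matrix $g(u)$, let $X\circ g$ be the result of the substitution $e_j\mapsto g(u_j)e_j$, $f_l\mapsto g(v_l)f_l$. This operation respects products and commutes with $\delta$. We shall use
$$g_\alpha(u):\ (e^0,e^1)\mapsto(e^1,\ \alpha ue^1-e^0).$$

Call a balanced element *natural* if it satisfies two conditions. First, it is invariant under renaming the $\xi$-labels and under renaming the $\bar\xi$-labels, together with their variables. Second, each component depends only on $h$ and on the variables of its own labels, and is linear in each of its $e_j$ and $f_l$.

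A natural element is *regular* if its coefficients in the increasing basis become polynomials after multiplication by
$$\prod_{j<j'\text{ in }I}(h+u_j-u_{j'})\prod_{l<l'\text{ in }I'}(h-v_l+v_{l'}).\tag{3.2}$$
It has *simple kinematic poles* if they become polynomials after multiplication by (3.2) and by $\prod_{j\in I,\,l\in I'}(u_j-v_l)$. Both classes are closed under products, since reordering exchanges each pair at most once.

Degree always means total degree in $(u,v,h)$, that of the numerator minus that of the denominator.

**Proposition 1.**

(a) *We have $Z\circ g=Z$ for $g\in SL_2(\mathbb C)$, and $Z=1$ if all $e_j,f_l$ are parallel. Moreover*
$$Z\circ g_\alpha=Z\,e^{\alpha\tau}.\tag{3.3}$$

(b) *$Z$ has simple kinematic poles, and*
$$\operatorname*{res}_{u_j=v_l}Z=W(e_j,f_l)\,t_{jl}\,Z.\tag{3.4}$$

(c) *$Z_m$ is homogeneous of degree $-m$. Let $X$ be balanced of order $k$, with no pole along $h=0$. Then $(ZXZ^{-1})_m$ is divisible by $h^{m-k}$.*

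*Proof.* (a) The first two assertions hold because $\kappa$ depends on the vectors only through $W$. From (2.2),
$$[\tau,a(\psi)\cdot\bar a^1]=-2h\,\eta(\psi,e^1)\,\bar b,\qquad[\tau,a^1\cdot\bar a(\psi)]=2h\,b\,\bar\eta(\psi,e^1).$$
Since $\delta\tau=a(ue^1)\cdot\bar a^1-a^1\cdot\bar a(ue^1)$, we get
$$[\tau,K]=-2h(b\bar\eta+\eta\bar b),\qquad[\tau,\delta\tau]=-4h\,b\bar b.\tag{3.5}$$
The elements $b,\bar b,\eta,\bar\eta$ commute with $\tau$. Therefore
$$e^{-\alpha\tau}\kappa e^{\alpha\tau}=\kappa+2h\alpha(b\bar\eta+\eta\bar b),\qquad e^{-\alpha\tau}\delta(e^{\alpha\tau})=\alpha\,\delta\tau+2h\alpha^2b\bar b .$$
On the other hand, $K\circ g_\alpha=K+\alpha\,\delta\tau$. By (2.2), $\eta\circ g_\alpha=\eta+\alpha b$ and $\bar\eta\circ g_\alpha=\bar\eta+\alpha\bar b$. Comparison gives
$$\delta(e^{\alpha\tau})=e^{\alpha\tau}(\kappa\circ g_\alpha)-\kappa\,e^{\alpha\tau}.$$
Thus both sides of (3.3) solve $\delta Y=Y(\kappa\circ g_\alpha)$ with $Y_0=1$. The solution is unique.

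(b) Naturality is clear from (3.1). We use induction on the order. The only new denominator in order $m$ is $\sum_Iu_j-\sum_{I'}v_l$, and for $m=1$ it is allowed.

Let $m\ge2$, and let $G$ be the residue along this hyperplane. Lower orders have no pole there. So by (a), $G$ is invariant under $SL_2(\mathbb C)$ and under
$$g_0^{-1}g_\alpha=\begin{pmatrix}1&-\alpha u\\0&1\end{pmatrix}.$$
Let $z_1,\dots,z_{2m}$ be the variables $u_j,v_l$. As a multilinear form in the $2m$ vectors, $G$ is annihilated by $\sum_ix^{(i)}$ and $\sum_iz_ix^{(i)}$ for all $x\in\mathfrak{sl}_2$. Taking commutators, it is annihilated by all $\sum_iz_i^rx^{(i)}$. At a generic point of the hyperplane the $z_i$ are distinct, so $G$ is annihilated by each $x^{(i)}$. As $\mathbb C^2$ has no invariants, $G=0$.

On the hyperplane $u_j=v_l$, both sides of (3.4) satisfy $\delta Y=Y\kappa$, and they agree in order one. There $\delta$ remains invertible in orders $m\ge2$. This proves (3.4).

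(c) The degrees of $K$ and $h\eta\bar\eta$ are $0$ and $-1$, so (3.1) gives the homogeneity.

At $h=0$ the $\xi$'s anticommute and so do the $\bar\xi$'s. Hence a commutator of balanced elements without poles along $h=0$ is divisible by $h$. Write $Z=e^\Omega$. Then (3.1) reads
$$\sum_{r\ge0}\frac{(-\operatorname{ad}\Omega)^r}{(r+1)!}\,\delta\Omega=\kappa .$$
Since $\kappa_m$ is divisible by $h^{m-1}$, induction shows that $\Omega_m$ is also. Thus $\operatorname{ad}\Omega_m$ raises the order by $m$ and supplies a factor $h^m$. Apply this to $e^{\operatorname{ad}\Omega}X$. $\square$

## 4. Towers of Form Factors

A *tower* is a natural element $F$ with simple kinematic poles such that
$$\operatorname*{res}_{u_j=v_l}F=W(e_j,f_l)\,[t_{jl},F].\tag{4.1}$$
A balanced element has *type* $(d,q)$ if its part of order $m$ has degree at most $d-m$ and, for $m>q$, is divisible by $h^{m-q}$. We take $d,q\ge0$.

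By (3.4), the residue of $Z^{-1}$ is $-W(e_j,f_l)Z^{-1}t_{jl}$. Hence for regular $X$ the element
$$F[X]=ZXZ^{-1}$$
is a tower. If $X$ has type $(d,q)$, then so does $F[X]$, by Proposition 1(c).

**Proposition 2.** *A nonzero regular element of order $m$ has degree at least $-m$.*

*Proof.* Dividing by a power of $h$ lowers the degree and preserves regularity. So we may assume that the coefficient tensor $C$ of the component $I=I'=\{1,\dots,m\}$ has a nonzero value $G$ at $h=0$. Then $\deg G\le\deg C$.

Regard $G$ as a rational function of the $2m$ variables $u,v$ with values in multilinear forms on $E=\mathbb C^2\otimes V$. The space $E$ has the nondegenerate symmetric form $B=\varepsilon\otimes\varepsilon$.

Naturality gives $C(1,2)=-C(2,1)\check R(u_1-u_2)$. On the spin triplet $\check R=1$, and $C(2,1)$ has no pole at $h+u_1-u_2=0$. So the triplet part of $C$ has no such pole, and the residue of $G$ at $u_1=u_2$ is a spin singlet. Since $G$ is antisymmetric, this residue is symmetric in its first two arguments. It is therefore proportional to $B$ in them. By antisymmetry the same holds for all pairs of $u$'s, and likewise for pairs of $v$'s. It remains to prove the following statement.

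*Let $G(z_1,\dots,z_N)\neq0$ be a rational function with values in $N$-linear forms on $E$. Suppose that it has at most simple poles on the diagonals $z_i=z_j$ and no others, with residues proportional to $B(x_i,x_j)$. Then $\deg G\ge-N/2$.*

This is clear if $G$ is a polynomial. Otherwise we may assume that its residue at $z_1=z_2=z$ is $B(x_1,x_2)\,G'(z;z_3,\dots,z_N)\ne0$.

For a non-isotropic $x_3$, choose a non-isotropic $x_1=x_2$ orthogonal to it. On these arguments $G$ has no poles at $z_1=z_3$ or $z_2=z_3$, so $G'$ has none at $z=z_3$. Non-isotropic vectors span $E$, and the same reasoning applies to $z_4,\dots,z_N$. Thus $G'$ is a polynomial in $z$.

Any nonzero coefficient of this polynomial satisfies the hypothesis with $N-2$ variables and has degree at most $\deg G+1$. Induction completes the proof. $\square$

We now construct a second family of towers. Let $Z^\circ$ be the value of $Z$ at $e_j=(0,1)$, $f_l=(1,0)$, where all $W(e_j,f_l)=1$. For label sets with $|A|=|A'|$ put
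$$Q(A|A')=\det_{j\in A,\,l\in A'}\left[\frac{W(e_j,f_l)}{u_j-v_l}\right]\Big/\det_{j\in A,\,l\in A'}\left[\frac1{u_j-v_l}\right].$$
For regular $Y$ define
$$T[Y]=\sum_{I,I',A,A'}Q(A|A')\,M_{I,I'}(A|A'),\qquad M_{I,I'}(A|A')=\big(Z^\circ\,Y_{I,I'}\,(Z^\circ)^{-1}\big)_{I\sqcup A,\ I'\sqcup A'}.\tag{4.2}$$
The vectors in $Y_{I,I'}$ are not specialized.

**Proposition 3.**

(a) *If $Y$ is regular of order $k$, then $T[Y]$ is a tower, equal to $Y$ plus terms of higher order. If $Y$ has type $(d,q)$, then so does $T[Y]$.*

(b) *Every tower of type $(d,q)$ equals $T[Y]$ for a regular $Y$ whose components have order at most $d+q$.*

*Proof.* (a) Naturality is clear. By Cauchy's determinant formula, $Q$ has degree zero, and its denominator is the product of the Vandermonde determinants of $u_A$ and $v_{A'}$. We check that these poles cancel.

The element $M=M_{I,I'}(A|A')$ is invariant under exchanging two labels $j,j'\in A$. In a basis where they are adjacent, its coefficient satisfies $C(u_j,u_{j'})=-C(u_{j'},u_j)\check R(u_j-u_{j'})$. Since $\check R(0)=1$, it vanishes at $u_j=u_{j'}$. The same holds for $A'$. Thus $T[Y]$ has simple kinematic poles.

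A pole of $M$ at $u_j=v_l$ requires $j\in A$ and $l\in A'$. In that case
$$\operatorname*{res}_{u_j=v_l}M=\big[t_{jl},\,M_{I,I'}(A\setminus j\,|\,A'\setminus l)\big],\qquad Q(A|A')\big|_{u_j=v_l}=W(e_j,f_l)\,Q(A\setminus j\,|\,A'\setminus l).\tag{4.3}$$
This gives (4.1). The type is preserved by Proposition 1(c), whose proof also applies to $Z^\circ$, and because $Q$ has degree zero and does not contain $h$.

(b) Let $F$ be the tower, and define successively
$$Y_m=\big(F-T[Y_0+\dots+Y_{m-1}]\big)_m .$$
By induction, the element in parentheses is a tower of type $(d,q)$ with no components of order below $m$. By (4.1), $Y_m$ has no kinematic poles, so it is regular.

If $m>d+q$, then $h^{q-m}Y_m$ is regular and has degree at most $d+q-2m<-m$. Proposition 2 gives $Y_m=0$. $\square$

## 5. Diagonal Values

Let $\theta_j$ be real, and specialize $h=iU$ and $u_j=v_j=\theta_j$. On components $(S,S)$ define a linear functional by
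$$\varphi\big(\xi_{j_1\sigma_1}\cdots\xi_{j_m\sigma_m}\,\bar\xi_{j_1\sigma'_1}\cdots\bar\xi_{j_m\sigma'_m}\big)=D_m(\theta_{j_1},\dots,\theta_{j_m})_{\sigma,\sigma'}.$$
By (D2), this does not depend on the chosen ordering of $S$. By (D3),
$$\varphi(t_{jj}Y)=\varphi(Y)=\varphi(Yt_{jj})\qquad\text{if }Y=Y_{S,S}\text{ and }j\notin S.\tag{5.1}$$
The elements $t_{jj}$ have square zero, and they commute by the unitarity of $\check R$. Put $E_\nu=\prod_j(1+\nu_jt_{jj})$, so that $E_\nu E_\mu=E_{\nu+\mu}$.

Let $F$ be a tower or $Z$. If we first set $f_j=e_j$, the poles at $u_j=v_j$ disappear, because $W(e_j,e_j)=0$. For distinct $\theta_j$ we can then make the above specialization. Denote the result by $F^{\rm d}$. For a tower, put
$$\Phi_m(F)=\varphi\big(F^{\rm d}_{S,S}\big),\qquad S=\{1,\dots,m\}.$$
This is a symmetric function of the pairs $(\theta_j,e_j)$ and a quadratic form in each $e_j$.

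We also need other ways of approaching the diagonal. Let $u_j=\theta_j$, $v_j=\theta_j+\epsilon_j$ and $f_j=e_j+\epsilon_j\dot f_j$, with $\dot f_j$ analytic in $\epsilon_j$. Expand $Z$ by linearity in each $f_j$. A factor $e_j$ removes the pole at $u_j=v_j$, while a factor $\epsilon_j\dot f_j$ picks out the residue (3.4). Hence
$$\lim_{\epsilon\to0}Z=E_\nu Z^{\rm d},\qquad\lim_{\epsilon\to0}F[X]=E_\nu\,F[X]^{\rm d}\,E_{-\nu},\qquad \nu_j=-W\big(e_j,\dot f_j(0)\big).\tag{5.2}$$
By (5.1), the value of $\varphi$ on the component $(S,S)$ of the second limit is again $\Phi_m(F[X])$.

**Proposition 4.** *If the components of a regular $Y$ have order at most $r$, then $\Phi_m(T[Y])=0$ for $m>2r$. Consequently, a tower $F$ of type $(d,q)$ has $\Phi_m(F)=0$ for $m>2(d+q)$.*

*Proof.* Consider a term of (4.2) with $I\sqcup A=I'\sqcup A'=S$. Since $|I\cup I'|\le2r<m$, the set $C=A\cap A'$ is not empty.

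Put $f=e$. By (4.3), $Q(A|A')$ is divisible by $\pi_C=\prod_{j\in C}(u_j-v_j)$, and the quotient is finite at distinct $\theta_j$. The only poles of $M$ near this point are at $u_j=v_j$ with $j\in C$. So $\pi_CM$ is finite there. For any $j\in C$, (4.3) shows that its value has the form $[t_{jj},Y']$. By (5.1), $\varphi$ annihilates it.

The last assertion follows from Proposition 3(b). $\square$

**Proposition 5.** *For every tower $F$, the function $\Phi_m(F)$ extends to a real analytic function of $\theta\in\mathbb R^m$.*

*Proof.* The product of $\Phi_m$ and $\prod_{j<l}(\theta_j-\theta_l)^2$ is real analytic. By symmetry it suffices to exclude a pole at a generic point of the hyperplane $\theta_1=\theta_2$.

At such a point, exchanging the $\bar\xi$-labels $1$ and $2$ preserves the relations. It multiplies the component $(S,S)$ by $-1$, since $\check R(0)=1$. So (5.1) implies
$$\varphi([t_{12},Y])=\varphi([t_{21},Y'])=0\qquad\text{at }\theta_1=\theta_2,\tag{5.3}$$
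whenever these commutators lie in the component $(S,S)$.

Set $f=e$, $\alpha=u_1-v_2$ and $\beta=u_2-v_1$. Near our point, $\alpha\beta F_{S,S}$ is holomorphic. Write $F_{S,S}=F^++F^-$, with $F^\pm$ even and odd under exchanging only the vectors $e_1$ and $e_2$. Let $\Phi^\pm$ be the corresponding parts of $\Phi_m$. On the diagonal, $\alpha=-\beta=\theta_1-\theta_2=:\theta$.

By (4.1), the double residue at $\alpha=\beta=0$ is
$$-W(e_1,e_2)^2\,\big[t_{12},[t_{21},F_{S',S'}]\big],\qquad S'=S\setminus\{1,2\}.$$
It is even in $e_1,e_2$, and (5.3) annihilates it. Thus $\theta^2\Phi^+$ vanishes at $\theta=0$. This function is symmetric in $\theta_1,\theta_2$, so it vanishes to second order.

The odd part has no double residue, so $F^-=N_1/\alpha+N_2/\beta$ with holomorphic $N_1,N_2$. On $\alpha=0$ we have $N_1=[t_{12},Y_1]$, where $Y_1$ is the odd part of $W(e_1,e_2)F_{S\setminus1,S\setminus2}$. The residue of this last product at $\beta=0$ is even, so $Y_1$ is holomorphic. Similarly $N_2=[t_{21},Y_2]$ on $\beta=0$, with $Y_2$ holomorphic. By (5.3), $\theta\,\Phi^-$ vanishes at $\theta=0$. $\square$

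## 6. The Integral Formula

Let $X$ be a balanced polynomial in the elements $a_\sigma(\psi)$ and $\bar a_\sigma(\psi)$. It is regular and has some type $(d,q)$. Define
$$\mathcal I(X)=\sum_{m=0}^{2(d+q)}\frac1{m!}\int_{[0,\pi]^m}\frac{d^mk}{\pi^m}\ \Phi_m(F[X]),\tag{6.1}$$
where in the integrand we substitute
$$\theta_j=2\cos k_j,\qquad (e^0_j)^2\mapsto1,\qquad(e_j^1)^2\mapsto1,\qquad e^0_je^1_j\mapsto\cos k_j.\tag{6.2}$$
The integrands are analytic by Proposition 5.

Next we attach such an element to a local operator. Define
$$\psi_0=e^0,\qquad\psi_1=e^1,\qquad\psi_{y+1}=u\psi_y-\psi_{y-1}.$$
The four states of site $y$ are created by $1,\ c^\dagger_{y\uparrow},\ c^\dagger_{y\downarrow},\ c^\dagger_{y\uparrow}c^\dagger_{y\downarrow}$. Assign to them the elements
$$\mathsf M_y^{s}=1,\quad i^ya_\uparrow(\psi_y),\quad i^ya_\downarrow(\psi_y),\quad i^{2y}a_\uparrow(\psi_y)a_\downarrow(\psi_y).$$
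Define $\bar{\mathsf M}^s_y$ in the same way with $\bar a$ and $-i$. Then
$$\sum_s\mathsf M^s_y\bar{\mathsf M}^s_y=e^{\tau_y},\qquad \tau_y=a(\psi_y)\cdot\bar a(\psi_y).$$

For a configuration $s=(s_1,\dots,s_n)$ put $\mathsf M^s=\mathsf M_1^{s_1}\cdots\mathsf M_n^{s_n}$. Let $|s\rangle$ be the Fock vector with creation operators in the same order, and let $|s|$ be its number of electrons. For an operator $O$ on the sites $1,\dots,n$ put
$$X_O=\Big(\sum_{|s|=|s'|}\langle s'|O|s\rangle\,\mathsf M^s\,\bar{\mathsf M}^{s'}\Big)\,e^{-\tau_n}\cdots e^{-\tau_1}.\tag{6.3}$$
In each monomial, site $y$ contributes at most four factors $a(\psi_y)$ and four factors $\bar a(\psi_y)$, and $\deg\psi_y=y-1$. Thus $X_O$ has order at most $4n$ and degree at most $4n(n-1)$. So it has type $(4n^2,4n)$.

Define $F^O_m(k)\in\operatorname{End}V^{\otimes m}$ as follows. Its entry $(\sigma',\sigma)$ is the coefficient of $\xi_{1\sigma_1}\cdots\xi_{m\sigma_m}\bar\xi_{1\sigma'_1}\cdots\bar\xi_{m\sigma'_m}$ in $(ZX_OZ^{-1})^{\rm d}$, after the substitution (6.2). With this definition the right side of (1.2) is $\mathcal I(X_O)$.

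**Theorem.** *For every $U>0$, formula (1.2) defines a translation invariant ground state of the Hubbard Hamiltonian (1.1), with one electron per site.*

Here we prove that it defines a translation invariant state. The density and the energy are calculated in the next section.

Take $L$ sites and $L$ labels. The adjacency matrix of the path $1,\dots,L$ has eigenvalues and normalized eigenvectors
$$\theta_j=2\cos\frac{\pi j}{L+1},\qquad\chi_j(y)=\sqrt{\frac2{L+1}}\,\sin\frac{\pi jy}{L+1}.$$
With $e_j=f_j=(0,\chi_j(1))$ we have $\psi_y(\theta_j,e_j)=\chi_j(y)$. Let $\varphi_L$ be $\varphi$ applied to the component containing all $L$ labels of both kinds. Define a matrix on the Fock space of $L$ sites by
$$\langle s|\rho_L|s'\rangle=\varphi_L\big(\mathsf M^s\bar{\mathsf M}^{s'}\big).$$
It is supported on states with $L$ electrons. The coefficients of $\bar{\mathsf M}^{s}$ are the complex conjugates of those of $\mathsf M^s$, because $h$ is imaginary. Hence $\rho_L=wD_Lw^\dagger$ for a rectangular matrix $w$, and $\rho_L\ge0$ by (D1).

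Put $\mathcal U_x=e^{\tau_1}\cdots e^{\tau_x}$. Let $X^{(x)}$ denote $X$ evaluated on the diagonal at
$$e_j=f_j=(\chi_j(x),\chi_j(x+1)),\tag{6.4}$$
and set
$$\mathcal I_{L,x}(X)=\varphi_L\big(\mathcal U_x\,X^{(x)}\,\mathcal U_x^{-1}\,\mathcal U_L\big).$$
Let $O^{(x)}$ be $O$ placed on the sites $x+1,\dots,x+n$. Summing over the states of all other sites gives
$$\operatorname{tr}(\rho_LO^{(x)})=\mathcal I_{L,x}(X_O).$$
The phases $i^x$ cancel because $|s|=|s'|$ in (6.3).

We now apply the total difference identity. For generic $u,v$, start from the parallel vectors $(0,\chi_j(1))$, where $Z=1$, and apply (3.3) $x$ times with $\alpha=1$. This shows that $\mathcal U_x$ is $Z$ evaluated on the vectors $(\psi_x,\psi_{x+1})$. Passing to $u=v=\theta$ by (5.2), we obtain
$$\mathcal U_x=E_\nu Z^{\rm d},$$
with the vectors (6.4). The component $(\{j\},\{j\})$ of $Z^{\rm d}$ is zero, so $\nu_j=\sum_{y\le x}\chi_j(y)^2$.

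At $x=L$ the vectors (6.4) are again parallel, and all $\nu_j=1$. Hence $\mathcal U_L=E_1$, and
$$\mathcal I_{L,x}(X)=\varphi_L\big(E_\nu\,F[X]^{\rm d}\,E_{1-\nu}\big)=\sum_{S\subset\{1,\dots,L\}}\Phi_{|S|}(F[X])\big((\theta_j,e_j)_{j\in S}\big).\tag{6.5}$$
Indeed, only components $(S,S)$ of $F[X]^{\rm d}$ contribute. By (5.1), each label outside $S$ gives the factor $\nu_j+(1-\nu_j)=1$. Taking $X=1$ shows that $\operatorname{tr}\rho_L=1$.

By Proposition 4, only $|S|\le2(d+q)$ occurs in (6.5), whatever the length $L$. Let $x\to\infty$ and $L-x\to\infty$. For $r,r'\in\{0,1\}$, the measure with masses $\chi_j(x+r)\chi_j(x+r')$ at the points $\theta_j$ has total variation at most one. Each of its moments counts walks on the path, and eventually equals the corresponding moment on $\mathbb Z$. So it converges weakly to the image of $\cos((r-r')k)\,dk/\pi$ under $\theta=2\cos k$.

The coefficients of $\Phi_m$ are continuous on $[-2,2]^m$ by Proposition 5. All the masses are $O(1/L)$, so terms with repeated labels may be added at a cost $O(1/L)$. Therefore
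$$\mathcal I_{L,x}(X)\longrightarrow\mathcal I(X).\tag{6.6}$$
Thus (1.2) is a limit of states, and the limit does not depend on the position of $O$. It is a translation invariant state.

## 7. Density and Energy

Inspect the four states of a site. On the vector $\sum_s\mathsf M^s|s\rangle$, the operators $c_{x\sigma}$ and $c_{x+1,\sigma}$ act by inserting $i^xa_\sigma(\psi_x)$ and $i^{x+1}a_\sigma(\psi_{x+1})$ between $\mathsf M_x$ and $\mathsf M_{x+1}$. Both come with the same sign, the parity of the number of electrons remaining on the sites $\le x$. This sign cancels against the one from the barred factor. By (6.6),
$$\langle n_{x\uparrow}+n_{x\downarrow}\rangle=\mathcal I(\tau),\qquad\langle n_{x\uparrow}n_{x\downarrow}\rangle=\mathcal I(b\bar b),\qquad\sum_\sigma\langle c^\dagger_{x\sigma}c_{x+1,\sigma}+\text{h.c.}\rangle=i\,\mathcal I(K).\tag{7.1}$$
Such insertions give better bounds than (6.3). For example, $\mathbf S_x\cdot\mathbf S_{x+1}$ corresponds to an insertion of type $(2,2)$, so at most eight integrations occur.

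Let $X$ be $\tau$ or $K$. It has type $(1,1)$, so in Proposition 3(b) only $Y_1=X$ and $Y_2$ can appear. Since $Q(j|l)=W(e_j,f_l)$, both $F[X]_2$ and $T[X]_2$ equal $[Z_1,X]$. Hence $Y_2=0$, and Proposition 4 gives $\Phi_m(F[X])=0$ for $m>2$.

Write $W=W(e_1,e_2)$ and $\theta=\theta_1-\theta_2$. For two labels, on the diagonal,
$$Z_1=\frac W\theta\,(t_{12}+t_{21}),\qquad K=W\,(t_{12}-t_{21}).$$
For $\tau$ we find $\Phi_1=(e_1^1)^2$ and $[Z_1,\tau]=0$. So the density is one.

For $K$ we have $\Phi_1=0$. By (2.1),
$$\varphi(t_{21}t_{12})=-\operatorname{tr}\big(D_2\check R(\theta)\big),\qquad\varphi(t_{12}t_{21})=-\operatorname{tr}\big(D_2\check R(-\theta)\big).$$
Then (D4) gives
$$\Phi_2(F[K])=\frac{2W^2}\theta\operatorname{tr}\Big(D_2\big(\check R(-\theta)-\check R(\theta)\big)\Big)=-8h\,W^2p(\theta).\tag{7.2}$$

To treat $b\bar b$, use (3.3) in the form
$$F[K]\circ g_\alpha=F\big[e^{\alpha\tau}(K+\alpha\,\delta\tau)e^{-\alpha\tau}\big].$$
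By (3.5), the coefficient of $\alpha^2$ on the right is $-4hF[b\bar b]$. By the remark after (5.2), $\Phi_m$ of the left side is $\Phi_m(F[K])$ evaluated at the vectors $g_\alpha(\theta_j)e_j$. This substitution changes $W$ to $W+\alpha\theta e_1^1e_2^1$. Therefore $\Phi_m(F[b\bar b])=0$ for $m\ne2$, and
$$\Phi_2(F[b\bar b])=2\theta^2p(\theta)\,(e_1^1e_2^1)^2.\tag{7.3}$$

Under (6.2), $W^2$ becomes $2-2\cos k_1\cos k_2$. Write $J_r=J_r(2t)$ for the Bessel functions. Integrating (7.2) and (7.3) gives
$$-i\,\mathcal I(K)=-8\int_0^\infty\frac{J_0^2-J_1^2}{1+e^{Ut}}\,dt,\qquad U\,\mathcal I(b\bar b)=-\int_0^\infty\frac{\partial_t^2(J_0^2)}{1+e^{Ut}}\,dt .$$
We have $-\partial_t^2(J_0^2)=8(J_0^2-J_1^2)-4J_0J_1/t$. So the energy per site of our state is
$$-\frac U4-4\int_0^\infty\frac{J_0(2t)J_1(2t)}{t\,(1+e^{Ut})}\,dt.\tag{7.4}$$

This is the Lieb–Wu energy. Precisely, (7.4) is the limit, over $L\equiv2\pmod4$, of $L^{-1}$ times the lowest eigenvalue of (1.1) on a ring of $L$ sites with $L$ electrons. The formula is from [LW], and a proof is given in [G].

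Other electron numbers do not give a lower energy per site. By the $\eta$-pairing symmetry [YZ], the lowest eigenvalue on an even ring is attained with $L$ or $L-1$ electrons. In the second case, some $c^\dagger_{x\sigma}$ maps a normalized ground vector to a vector of squared norm at least $1/2$. This raises the energy by at most $2\|[H,c^\dagger_{x\sigma}]\|$, which is bounded in $L$.

Restricting any translation invariant state to $L$ sites now shows that its energy per site is at least (7.4). Our state attains this value. The Theorem is proved. $\square$

## 8. Strong Coupling Expansion

The finiteness of (1.2) transfers the arithmetic properties of the Heisenberg chain to the Hubbard chain, in all orders of $1/U$.

**Proposition 6.** *Let $O$ act on $n$ consecutive sites. The function $\langle O\rangle$ given by (1.2) extends holomorphically to $\operatorname{Re}U>0$. For $U>4$ it is the sum of a convergent series $\sum_{r\ge0}\gamma_rU^{-r}$. If the matrix elements of $O$ lie in $\mathbb Q(i)$, then every $\gamma_r$ is a polynomial over $\mathbb Q(i)$ in $\log2,\zeta(3),\zeta(5),\dots$, of degree at most $4n(n+1)$.*

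*Proof.* Split $X_O$ into its finitely many homogeneous parts. Each gives a tower, whose diagonal value has the form $h^N\Psi(\lambda)$ with $N\in\mathbb Z$ and $\Psi$ meromorphic.

By Proposition 5, $\Psi$ has no poles at $\lambda_j=\lambda_l$. By (3.2) and (D5), its poles lie where some $\lambda_j-\lambda_l$ is a nonzero integer. On the domain of integration, $\lambda_j-\lambda_l$ is a number in $[-4,4]$ divided by $iU$. So no pole is met if $\operatorname{Re}U>0$ or if $|U|>4$.

Thus $\langle O\rangle$ is holomorphic in these regions and has at most a pole at infinity. There is no pole, because $|\langle O\rangle|\le\|O\|$ for $U>0$.

The Taylor coefficients of $\sum_{r\ge1}(-1)^{r+1}r/(r^2-\lambda^2)$ are $\log2$ and rational multiples of odd zeta values. By (D5), the product of $\Psi$ and a suitable nonzero polynomial over $\mathbb Q$ has Taylor coefficients of degree at most $m/2$ in these numbers. Division by that polynomial is a $\mathbb Q$-linear operation, so the same holds for $\Psi$. Finally, $m\le8n(n+1)$, and all integrals $\int_0^\pi\cos^rk\,dk/\pi$ are rational. $\square$
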